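\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Hh}{\mathcal H^1}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{rmk}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}

\begin{document}

\title{{\bf Hierarchical fragmentation of a brittle thin film}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine, for all times, the quasistatic crack evolution of a stiff, linearly elastic film which shrinks on an elastic foundation. Every rectifiable crack is allowed to compete. The initial shape is any right-angled curvilinear quadrilateral close to a rectangle whose aspect ratio lies in an explicit range. We prove that the evolution is unique and is an infinite binary cascade. Each fragment stays intact up to a critical load, and is then cut in two by a single smooth arc which meets the older cracks at right angles. The fragments converge exponentially fast to rectangles, and the total crack length grows like the power $2/3$ of the load.\\

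\noindent {\bf MSC 2020: }74R10, 74K35, 49Q20, 49J45, 35R35.
\end{abstract}

\section{Introduction}

\noindent A central promise of the variational theory of brittle fracture \cite{FM} is that the crack path is an output of the model. Its mathematical development has mostly concerned the existence of evolutions \cite{FL,DFT,FS} and their behavior under singular limits. For thin films, Babadjian \cite{B} proved that bounded three-dimensional evolutions converge to two-dimensional ones as the thickness vanishes. For a film attached to a substrate, dimension reduction leads to a brittle membrane on an elastic foundation \cite{LB2,BH}, a model which was already used in \cite{XH}. These results identify a limit problem, but they do not say which cracks it produces.

Experiments suggest a definite answer. Glazes and drying gels break by successive divisions of their fragments. A new crack meets the older ones at right angles, and the fragments have four sides on average \cite{BDC,BPC}. Such hierarchical networks differ from those with $120^\circ$ junctions, which are seen when cracks form simultaneously or are allowed to heal. For numerical studies we refer to \cite{LB2,FY,TEB}.

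The closest rigorous results are one-dimensional. For a bar on a foundation, the evolution by successive bisections is computed in \cite{LB1}, and the exponent $2/3$ for the density of cracks appears in \cite{BCS}. There a crack is a point, so no question of path arises. To our knowledge, no evolution with a two-dimensional crack network has been determined in the model of \cite{FM}. The difficulty is that minimality is global. At every load a candidate must be compared with all rectifiable sets, and no truncation or maximum principle is available in linearized elasticity.

In this paper we derive hierarchical fragmentation from the variational model (Theorem \ref{main}). The result is exact: it holds at finite stiffness, for every Poisson ratio and for all loads. It does not depend on a symmetry, since it covers an open set of right-angled curvilinear quadrilaterals. In particular, the cascade of rectangles attracts nearby shapes. There are two restrictions. The film must be small compared with the shear-lag length of the foundation, and its shape must be close to a rectangle with a suitable aspect ratio. Some condition on the ratio is necessary (Remark \ref{square}). The theorem also applies to any such fragment of a larger film (Remark \ref{local}). We take the two-dimensional model as given and do not consider debonding.

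The proof has three parts. For an infinitely stiff film, a sharp inequality for partitions shows that halving is the most efficient way to break a rectangle (Section \ref{rigid}). We then show that, for a large finite stiffness and a nearby shape, the optimal crack is exactly one smooth arc (Sections \ref{tools} and \ref{one}). For the scalar Mumford--Shah functional, local minimality was deduced from the second variation in \cite{CMM,BM}. Our cracks end on a free boundary, where the interior regularity theory of \cite{FLS} does not apply. We use instead a Lipschitz approximation of the crack, based on the Korn inequality of \cite{CCS}. That short cracks cannot compete with a bounded stress is an idea taken from \cite{CGP2}. Finally, we prove that the passage from a fragment to its two halves contracts a suitable distance to rectangles, so that the argument can be repeated indefinitely (Section \ref{evolution}).\\

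We write $c_U$ for the centroid of $U\subset\Rb^2$, and $M(U):=\int_U|x-c_U|^2dx$. A {\it crack} is a countably rectifiable set of finite length, and cracks are identified up to $\Hh$-null sets. A {\it rigid motion} is an affine map with skew-symmetric gradient. Note that
\begin{equation}\label{orth}
x-c_U\ \text{ is orthogonal in $L^2(U;\Rb^2)$ to every rigid motion.}
\end{equation}
For the space $GSBD^2$, the strain $e(w)$ and the jump set $J_w$, see \cite{DM}. By Theorem 11.3 there, a sequence with $\|w_n\|_{L^2}+\|e(w_n)\|_{L^2}+\Hh(J_{w_n})$ bounded has a subsequence converging a.e.\ to some $w\in GSBD^2$. Moreover $e(w_n)\rightharpoonup e(w)$, and $\Hh(J_w\cap A)\le\liminf\Hh(J_{w_n}\cap A)$ for every open set $A$.

\section{Formulation of the problem}

\subsection{The physical configuration}

\noindent{\bf Energy: }The film has thickness $\varepsilon$ and occupies a bounded Lipschitz domain $\omega\subset\Rb^2$. Under a shrinkage strain $\alpha\,{\rm Id}$, the energy of an in-plane displacement $u$ with crack $K$ is
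$$\frac{\varepsilon E}2\int_\omega Q(e(u)+\alpha\,{\rm Id})\,dx+\frac{\mathsf k}2\int_\omega|u|^2dx+\varepsilon G_c\Hh(K).$$
Here $Q(\xi)=\mathbb A\xi\cdot\xi$ is any positive definite isotropic quadratic form on symmetric matrices, $E$ is an elastic modulus, $\mathsf k$ is the stiffness of the foundation and $G_c$ is the toughness. Set $u=\alpha(w-x)$, $\ell=(\varepsilon E/\mathsf k)^{1/2}$ and $t=\alpha(\mathsf k/2\varepsilon G_c)^{1/2}$. Dividing by $\varepsilon G_c$ and minimizing in $w$ gives
$$\E(t,K):=t^2\mathcal B(K)+\Hh(K),\qquad \mathcal B(K):=\min_{J_w\subset K}\int_\omega\big(\ell^2Q(e(w))+|w-x|^2\big)dx,$$
where $w$ ranges over $GSBD^2(\omega)$.\\

\noindent{\bf Quasistatic evolution: }This is a family of cracks $K(t)\subset\omega$, $t\ge0$, with $K(0)=\emptyset$ and the following properties:
\begin{itemize}
\item[(i)]{\it Irreversibility: }$K(s)\subset K(t)$ for $s\le t$;
\item[(ii)]{\it Minimality: }$\E(t,K(t))\le\E(t,K)$ for every crack $K\supset K(t)$;
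\item[(iii)]{\it Energy balance: }$\E(t,K(t))=\int_0^t2s\,\mathcal B(K(s))\,ds$.
\end{itemize}

\subsection{The rescaled configuration}

\noindent{\bf Fragments: }A {\it quadrangle} is a domain $P$ bounded by four $C^2$ arcs, with four interior angles equal to $\pi/2$. Let $a_P\ge b_P$ be the mean lengths of its two pairs of opposite sides, which we call long and short. Let $\delta_P$ be $a_P$ times the maximal absolute curvature of the sides. Thus $\delta_P=0$ exactly when $P$ is a rectangle.

Put $q=b_P/a_P$ and $R=R_q:=(-1,1)\times(-q,q)$. Throughout, $q\in[q_0,3/4]$ for some fixed $q_0>0$, and constants may depend on $q_0$ and $Q$. If $\delta_P$ is small, then after a similarity
\begin{equation}\label{normal}
a_P=2,\qquad P=\Phi(R),\qquad \|\Phi-\id\|_{C^2(\overline R)}\le C\delta_P .
\end{equation}
Indeed, one can parametrize the sides with constant speed and extend to $R$ by bilinearly blended (Coons) interpolation. We then say that $P$ is {\it normalized}.\\

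\noindent{\bf Energy (rescaled): }Apply the same similarity to $x$ and $w$. The energy of a detached fragment $P$ becomes a positive multiple of
\begin{equation}\label{resc}
\I_\gamma(w):=B(w)+\gamma\Hh(J_w),\qquad B(w):=\int_P\big(\Lambda Q(e(w))+|w-x|^2\big)dx,
\end{equation}
where, in terms of the original length $a_P$,
\begin{equation}\label{param}
\Lambda=(2\ell/a_P)^2,\qquad \gamma=8/(t^2a_P^3).
\end{equation}
In particular, smaller fragments are stiffer. Our main result is the following.

\begin{thm}\label{main}
Let $\rho\in(\frac43\,2^j,\frac32\,2^j)$ for some integer $j\ge0$. There exist $\delta_0,C>0$ and $\theta\in(0,1)$, depending only on $\rho$ and $Q$, with the following property. Let $\omega$ be a quadrangle such that
\begin{equation}\label{hyp}
|a_\omega/b_\omega-\rho|+\delta_\omega+a_\omega/\ell\le\delta_0 .
\end{equation}
Then there is an infinite binary tree of quadrangles with root $\omega$, and each quadrangle $P$ of the tree carries a load $t_P>0$ and a $C^2$ arc $\Gamma_P$, such that:
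\begin{itemize}
\item[(a)] $\Gamma_P$ joins the two long sides of $P$, meets them at right angles, and divides $P$ into its two children. Each child $P'$ satisfies $t_{P'}>t_P$.
\item[(b)] A family $K(t)$ is a quasistatic evolution if and only if, for every $t$, $K(t)$ is the union of all the arcs $\Gamma_P$ with $t_P<t$ and of some of those with $t_P=t$.
\item[(c)] If $P$ belongs to the $n$-th generation, then
$$\delta_P+|t_P^2a_P^3-16|\le C\theta^n,\qquad C^{-1}2^{-n/2}a_\omega\le b_P\le a_P\le C2^{-n/2}a_\omega .$$
Consequently, $C^{-1}|\omega|t^{2/3}\le\Hh(K(t))\le C|\omega|t^{2/3}$ for all $t>t_\omega$.
\item[(d)] If $\omega$ is a rectangle, then so is every $P$, and $\Gamma_P$ is the segment joining the midpoints of its long sides.
\end{itemize}
\end{thm}

\section{The rigid limit}\label{rigid}

\subsection{A sharp inequality for partitions}

\noindent When $\Lambda=\infty$, a partition $\{P_i\}$ of $R$ releases the energy $M(R)-\sum_iM(P_i)=\sum_i|P_i||c_{P_i}|^2$. We show that halving releases the most energy per unit length of crack.

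\begin{proposition}\label{part}
Let $q\le3/4$, and let $\{P_i\}$ be a Caccioppoli partition of $R$ with interface $K=R\cap\bigcup_i\partial^*P_i$. Then
\begin{equation}\label{partineq}
\sum_i|P_i||c_{P_i}|^2\le\tfrac12\Hh(K).
\end{equation}
Equality holds only if $K=\emptyset$ or $K=R\cap\{x_1=0\}$.
\end{proposition}

\noindent{\it Proof. }The function $f(x_1)=(3x_1^2-1)/4$ has zero mean on $R$. It therefore suffices to prove that every set $P\subset R$ of finite perimeter, with centroid $c$, satisfies
\begin{equation}\label{cell}
|P||c|^2-\int_Pf\,dx\le\tfrac14\Hh(R\cap\partial^*P).
\end{equation}
We may assume that $c_2\ge0$. Set $s=\min(c_2,q/2)^2$ and write the left hand side as
$$\int_P\big(2c_1x_1-c_1^2-f(x_1)-s\big)dx+\int_P\big(2c_2x_2-c_2^2+s\big)dx .$$

We estimate the first integral on horizontal slices. An interval of length $l$ has its midpoint $m$ in $[-1+l/2,1-l/2]$, so its contribution is at most
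$$l\Big(\frac{m^2}4-\frac{l^2}{16}+\frac14-s\Big)\le l\Big(\frac12-s-\frac l4\Big)\le\Big(\frac12-s\Big)^2 .$$
The contribution is nonpositive if $l=2$. Every shorter interval has an endpoint in $(-1,1)$.

We estimate the second integral on vertical slices. A full slice contributes at most $0$. Any other slice contributes at most the integral of the positive part of the integrand, which for $c_2>0$ is $(2qc_2-c_2^2+s)^2/(4c_2)$. This equals $q^2c_2$ for $c_2\le q/2$ and is nonincreasing for $c_2\in[q/2,q]$. Hence it is at most $q^2\sqrt s$.

The left hand side of (\ref{cell}) is thus at most
$$\int_{R\cap\partial^*P}\Big[\big(\tfrac12-s\big)^2|\nu_1|+q^2\sqrt s\,|\nu_2|\Big]d\Hh\le\tfrac14\big[(1-2s)^4+16q^4s\big]^{1/2}\Hh(R\cap\partial^*P).$$
The last bracket is convex in $s$ and equals $1$ at $s=0$. At $s=q^2/4$ it equals $(1-q^2/2)^4+4q^6$. This is a convex function of $q^2$, equal to $1$ at $q=0$ and smaller than $0.98$ at $q=3/4$. So the bracket is smaller than $1$ whenever $s>0$, and (\ref{cell}) follows.

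Suppose that equality holds in (\ref{cell}) with a positive perimeter. Then $s=0$ and $\nu_2=0$ a.e. Moreover, each interval in a horizontal slice has length $1$ and only one endpoint in $(-1,1)$. Hence $P$ is the left or the right half of $R$.\hfill$\Box$

\begin{rmk}\label{square}{\rm
Inequality (\ref{partineq}) fails for $q=1$. The partition into four squares gives equality. Resolving its crossing into two triple junctions, inside a disc of radius $r$, saves a length of order $r$ and changes the left hand side by $O(r^2)$. A stiff square film therefore breaks before a midline becomes competitive, and Theorem \ref{main}(d) is false for it.}
\end{rmk}

\subsection{Compactness}

\begin{lemma}\label{comp}
Let $P_n$ be normalized quadrangles with $q_n\to q$ and $\delta_{P_n}\to0$. Let $\Lambda_n\to\infty$ and $\gamma_n\to1/2$, and let $w_n$ minimize (\ref{resc}). Along a subsequence, either $\Hh(J_{w_n})\to0$, or $\Hh(J_{w_n})\to2q$ and $w_n\to(\frac12\sgn x_1,0)$ locally in measure in $R$.
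\end{lemma}

\noindent{\it Proof. }Testing with $w=0$ gives $\limsup\I_{\gamma_n}(w_n)\le M(R)$. By compactness on interior rectangles, a subsequence converges a.e.\ to some $w\in GSBD^2(R)$ with $e(w)=0$. Such a map is a rigid motion on each set of a Caccioppoli partition $\{P_i\}$, whose interface satisfies $\Hh(K)\le\Hh(J_w)$. This is the piecewise rigidity theorem of \cite{CGP1}; in $GSBD$ it follows by applying Theorem 1.1 of \cite{CC} to the sequence $nw$. By Fatou's lemma, (\ref{orth}) and (\ref{partineq}),
$$M(R)\ge\int_R|w-x|^2dx+\tfrac12\limsup\Hh(J_{w_n})\ge\sum_iM(P_i)+\tfrac12\Hh(K)\ge M(R).$$
Hence $w=c_{P_i}$ on $P_i$, $\Hh(J_{w_n})\to\Hh(K)$, and equality holds in (\ref{partineq}).\hfill$\Box$

\section{A few tools}\label{tools}

\subsection{Uncracked fragments}

\noindent Let $U$ be a Lipschitz domain, and let $\Pi_U$ be the projection of $L^2(U;\Rb^2)$ onto the rigid motions. Denote by $\zeta_U$ the minimizer in $H^1(U;\Rb^2)$ of
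$$F_U(\zeta):=\int_U\big(Q(e(\zeta))+\Lambda^{-1}|\zeta|^2-2\zeta\cdot(x-c_U)+|\Pi_U\zeta|^2\big)dx ,$$
and by $W_U$ the integrand evaluated at $\zeta_U$. The last term makes $F_U$ coercive uniformly in $\Lambda\ge1$. It does not affect the minimizer, because $\Pi_U\zeta_U=0$ by (\ref{orth}). Hence the minimizer $w_U$ of $B$ in $H^1(U;\Rb^2)$ satisfies
\begin{equation}\label{uncr}
w_U=c_U+\Lambda^{-1}\zeta_U,\qquad B(w_U)=M(U)+\Lambda^{-1}F_U(\zeta_U).
\end{equation}

\begin{lemma}\label{ell}
Let $R'$ be $R$ or its left or right half, and let $U=\Phi(R')$. If $\|\Phi-\id\|_{C^2}+\Lambda^{-1}$ is small enough, then $\zeta_U\circ\Phi$ is bounded in $W^{2,3}(R')\subset C^{1,1/3}(\overline{R'})$, and depends continuously on $\Phi\in C^2$ in that norm.
\end{lemma}

\noindent{\it Proof. }We use the classical corner regularity for the isotropic traction problem \cite{G,KMR,MP}. If $f\in L^3(R')$ and $\Sigma\in W^{1,3}(R')$ is symmetric, then every $H^1$ solution of
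$$-{\rm div}\,\mathbb Ae(\zeta)=f\ \text{ in }R',\qquad \mathbb Ae(\zeta)n=\Sigma n\ \text{ on }\partial R'$$
belongs to $W^{2,3}(R')$. Indeed, the singular exponents at a right angle solve $\sin^2(\pi z/2)=z^2$. The only root with $0<{\rm Re}\,z\le2$ is $z=1$, which corresponds to a rotation. The value of $\Sigma$ at a corner is removed by subtracting a linear displacement.

Write $\sigma=(\mathbb Ae(\zeta))\circ\Phi$ and consider the operator
$$\zeta\circ\Phi\longmapsto\Big(\big(-{\rm div}\,\mathbb Ae(\zeta)+\Lambda^{-1}\zeta+\Pi_U\zeta\big)\circ\Phi,\ D\Phi^{-1}\sigma D\Phi^{-T}n\Big).$$
It maps $W^{2,3}(R')$ into the fixed space $L^3\times\{\Sigma n:\Sigma\in W^{1,3}\text{ symmetric}\}$, whose second factor carries the quotient norm. It depends continuously on $(\Phi,\Lambda^{-1})$, and it is an isomorphism at $(\id,0)$. So it remains an isomorphism nearby, with continuous inverse. A change of $q$ is a perturbation of the same kind, which gives uniformity in $q$.\hfill$\Box$

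\subsection{Short cracks}

\noindent In this subsection, $U$ ranges over a family of connected domains with bounded diameters and uniform Lipschitz character. All constants are uniform over the family.

\begin{lemma}\label{korn}
If $z\in GSBD^2(U)$ and $\Hh(J_z)$ is small enough, there is $v\in H^1(U;\Rb^2)$ with
$$\|e(v)\|_{L^2}\le C\|e(z)\|_{L^2},\qquad|\{v\ne z\}|\le C\Hh(J_z)^2 .$$
\end{lemma}

\noindent{\it Proof. }For a fixed domain, and hence for all discs by scaling, this is Theorem 4.1 of \cite{CCS} combined with the isoperimetric inequality. We check uniformity by a Whitney covering.

Let $d$ be the distance to $\partial U$. Call $y\in U$ bad if $\Hh(J_z\cap B(y,d(y)/2))>\eta\,d(y)$, where $\eta$ is small. For a large constant $A$, define the $1$-Lipschitz function
$$r(x)=\max\Big\{d(x),\ \sup_{y\text{ bad}}\big(A\,d(y)-|x-y|/A\big)\Big\}.$$
Cover $U$ by discs $B_i=B(x_i,r_i/10)$, $r_i=r(x_i)$, with bounded overlap. Take a subordinate partition of unity with $|\nabla\phi_i|\le C/r_i$. If $r_i=d(x_i)$, let $v_i$ be the Sobolev approximation of $z$ on $B(x_i,r_i/2)$. Otherwise, choose $y_i$ with $|y_i-x_i|\le r_i$ and $d(y_i)\ge cr_i$. Then let $v_i$ be the rigid motion closest to the Sobolev approximation on $B(y_i,d(y_i)/2)$. The discs $B_i$ of this second kind lie in $\bigcup_{y\text{ bad}}B(y,2A^2d(y))$. By Vitali's lemma, this union has area at most $C\Hh(J_z)^2$.

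If $B_i$ meets $B_k$, the discs used to define $v_i$ and $v_k$ are joined by a chain of boundedly many, substantially overlapping discs $B(y,d(y)/2)$ with $d(y)\ge cr_i$ and $|y-x_i|\le Cr_i$. These constants depend only on the family of domains. For $A$ large, the definition of $r$ shows that no such $y$ is bad. The exceptional sets therefore fill only a small part of each disc of the chain. The Korn--Poincar\'e inequality along the chain gives
$$\|v_i-v_k\|_{L^2(B_i\cap B_k\cap U)}\le Cr_i\|e(z)\|_{L^2(U_i)},$$
where $U_i$ is the union of the chains starting from $B_i$. The sets $U_i$ have bounded overlap. Hence $v=\sum_i\phi_iv_i$ has the required properties.\hfill$\Box$

\begin{lemma}\label{short}
Let $\Lambda\ge1$, and suppose that $\zeta_U=\bar\zeta+r$ with $\|\bar\zeta\|_{W^{1,\infty}}\le C$. Let $w\in GSBD^2(U)\cap L^2$ with $\Hh(J_w)$ small enough. Set $z=w-w_U$ and $D=\int_U(\Lambda Q(e(z))+|z|^2)dx$. Then, for every $\eta>0$,
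\begin{gather}
B(w)-B(w_U)\ge\tfrac12D-C\Hh(J_w)^2-C\Lambda^{-1}\|r\|_{H^1}^2,\label{short1}\\
|\{|z|>\eta\}|\le C\Hh(J_w)^2+C\eta^{-4}D^2.\label{short2}
\end{gather}
\end{lemma}

\noindent{\it Proof. }Take $v$ from Lemma \ref{korn} and let $A=\{v\ne z\}$. Since $|A|$ is small, Korn's inequality gives $\|v\|_{H^1}^2\le CD$. The embedding $H^1\subset L^4$ then yields (\ref{short2}).

Next, $B(w)-B(w_U)=D+2L(z)$, where
$$L(z)=\int_U\big(\mathbb Ae(\zeta_U)\cdot e(z)+(w_U-x)\cdot z\big)dx .$$
By the minimality of $w_U$ we have $L(v)=0$, so $L(z)=L(z-v)$ is an integral over $A$. Since $\|e(z-v)\|_{L^2}^2\le CD/\Lambda$ and $\|z-v\|_{L^2}^2\le CD$, we get
$$|L(z)|\le C\big(|A|^{1/2}+\Lambda^{-1/2}\|r\|_{H^1}\big)D^{1/2}.$$
Young's inequality gives (\ref{short1}).\hfill$\Box$

\subsection{Lipschitz approximation of an open crack}

\noindent Let $K\subset R$ be a relatively closed crack with normal $\nu$. Let $v\in C^1(R\setminus K;\Rb^2)$ with $e(v)\in L^2$, so that $v\in GSBD^2(R)$ and $J_v\subset K$. Denote by $n(y)$ the number of points of $K$ on the line $\{x_2=y\}$. For $\eta>0$, set
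\begin{align*}
X&=\int_K(1-|\nu_1|)\,d\Hh+\int_{-q}^q(n(y)-1)_+\,dy,\\
Y&=\int_R(|e(v)|-\eta)_+^2\,dx+\big|\{x\in R:\ |x_1|>\tfrac12,\ |v_1-\tfrac12\sgn x_1|>\eta\}\big| .
\end{align*}
We do not assume that $K$ is connected or that it separates $R$.

\begin{lemma}\label{lip}
There are absolute constants $\eta$, $L$ and $C$ with the following property. There exist an $L$-Lipschitz function $g$ on $[-q,q]$, with graph $G_g=\{x_1=g(x_2)\}$, and a set $Z\subset[-q,q]$, such that $|v_1-\frac12\sgn(x_1-g(x_2))|\le\frac1{10}$ whenever $x_2\notin Z$ and $x\notin K$, and
\begin{gather}
|Z|+\Hh(K\triangle G_g)+\int|g'|^2\le C(X+Y),\qquad \Hh(K)\ge2q+X-CY,\label{lip1}\\
\int|g'|\le\big(2\Hh(K)X\big)^{1/2}+C(X+Y).\label{lip2}
\end{gather}
\end{lemma}

\noindent{\it Proof. }{\bf Step 1. }Call $y$ regular if three conditions hold on the line $\{x_2=y\}$: $n(y)\le1$, $\int(|e(v)|-\eta)_+^2dx_1\le\eta^2$, and the set appearing in $Y$ has a slice of length less than $1/2$.

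On a regular line, $\int|\partial_1v_1|\,dx_1\le4\eta$. Moreover, $v_1$ is within $\eta$ of $-1/2$ at some point with $x_1<-1/2$, and within $\eta$ of $1/2$ at some point with $x_1>1/2$. So the line meets $K$ at exactly one point $(g(y),y)$, and
\begin{equation}\label{two}
|v_1(x_1,y)-\tfrac12\sgn(x_1-g(y))|\le5\eta .
\end{equation}
By Chebyshev's inequality, the irregular lines have measure at most $C(X+Y)$, and $|\{n=0\}|\le CY$. The area formula gives $\Hh(K)=2q+X-|\{n=0\}|$, which proves the second inequality of (\ref{lip1}).

For a Borel set $I\subset[-q,q]$, let $\mu(I)$ be the sum of three terms: the measure of the irregular points of $I$, the contribution of the strip $\{x_2\in I\}$ to $X$, and its contribution to $Y$. Then $\mu$ has mass at most $C(X+Y)$, and
\begin{equation}\label{strip}
\Hh(K\cap\{x_2\in I\})\le|I|+\mu(I).
\end{equation}

{\bf Step 2. }Let $I$ be an interval of length $r$ with $\mu(I)\le\eta r$. We claim that, for some $x_I$ and an absolute constant $A$, one has $|g-x_I|\le Ar$ on at least $70\%$ of $I$.

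Let $\phi(s)$ be the proportion of points $y\in I$ which are regular and satisfy $g(y)<s$. It suffices to show that the interval $\{s:\frac1{10}\le\phi(s)\le\frac8{10}\}$ has length at most $Ar$. Suppose not, and take $A$ to be an integer. By (\ref{strip}), the product of this interval with $I$ contains a square $S$ of side $r$ with $\Hh(K\cap S)\le2r/A$. Also $\int_S|e(v)|^2dx\le C\eta$. By Lemma \ref{korn}, scaled to $S$, and the Korn--Poincar\'e inequality, there is a rigid motion $a$ with
$$r^{-2}\int_{S\setminus S'}|v-a|^2dx\le C\eta,\qquad|S'|\le Cr^2/A^2 .$$
The constants here are independent of $\eta$ and $A$. Take $\eta$ small and $A$ large. By (\ref{two}), $|a_1-\frac12\sgn(x_1-g(x_2))|\le\frac1{10}$ on $95\%$ of $S$. Each sign occurs on at least $10\%$ of $S$. So the affine function $a_1=a_1(x_2)$ takes values in both $[-0.6,-0.4]$ and $[0.4,0.6]$, and lies in their union on $95\%$ of $I$. This is impossible.

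{\bf Step 3. }Let $Z$ be the set of points contained in some interval $I$ with $\mu(I)>\eta|I|$. Add to it the irregular points and the points where $g$ is not approximately continuous. The maximal inequality gives $|Z|\le C(X+Y)$.

Let $y\notin Z$ and let $I\ni y$ be an interval. Halve $I$ repeatedly, keeping a half $I_k$ which contains $y$. The sets given by Step 2 for $I_k$ and $I_{k+1}$ intersect, so $|x_{I_k}-x_{I_{k+1}}|\le2A|I_k|$. By approximate continuity, $x_{I_k}\to g(y)$. Hence $|g(y)-x_I|\le4A|I|$.

It follows that $g$ is $8A$-Lipschitz outside $Z$. Extend it from there with the same constant. The sets $K$ and $G_g$ coincide outside $\{x_2\in Z\}$. The remaining estimates follow from (\ref{strip}), the area formula and $\nu_2^2\le2(1-|\nu_1|)$.\hfill$\Box$

\section{The breaking of one fragment}\label{one}

\noindent In this section, $P=\Phi(R)$ is a normalized quadrangle and $\epsilon:=\delta_P+\Lambda^{-1}$ is small. We first construct an arc which satisfies the equilibrium conditions. We then prove that no other nonempty crack can be minimal.

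\subsection{Critical arcs}

\noindent For a small function $h$ on $[-q,q]$, set $\Psi_h(x)=(x_1+(1-x_1^2)h(x_2),x_2)$. This map sends $R$ onto itself and the midline $\{x_1=0\}$ onto $G_h$. The arc $\Gamma_h=\Phi(G_h)$ divides $P$ into a left part $P_h^-$ and a right part $P_h^+$, with centroids $c^\pm$. Let $T$ be its upward unit tangent and $\nu$ its unit normal pointing into $P_h^+$. Its curvature is $\kappa=\nu\cdot dT/d\sigma$, where $\sigma$ is arclength.

We say that $\Gamma_h$ is {\it critical} if it meets $\partial P$ at right angles and
\begin{equation}\label{EL}
\gamma\kappa=p+\Lambda^{-1}\big(W_{P_h^-}-W_{P_h^+}\big)\ \text{ on }\Gamma_h,\qquad p(x):=|x-c^-|^2-|x-c^+|^2 .
\end{equation}
We will need the quadratic form
$$\mathcal Q(h):=\int h^2-\frac1{4q}\Big(\int h\Big)^2-\frac1q\Big(\int x_2h\Big)^2 .$$
Since $\int x_2h=\frac12\int(q^2-x_2^2)h'$, it satisfies
\begin{equation}\label{Qlow}
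\mathcal Q(h)\ge\frac12\int h^2-\frac{q^3}4\Big(\int|h'|\Big)^2 .
\end{equation}

\begin{lemma}\label{crit}
If $\epsilon+|\gamma-\frac12|$ is small enough, there is a critical arc $\Gamma_h$ with $\|h\|_{C^2}\le C\epsilon$. For fixed $P$ and $\Lambda$, these functions $h$ form a precompact subset of $C^2$ as $\gamma$ varies. If $P=R$ and $\Phi=\id$, one can take $h=0$.
\end{lemma}

\noindent{\it Proof. }Up to $O(\delta_P+\|h\|_\infty^2)$, we have
$$c^\pm=\Big(\pm\frac12+\frac1{4q}\int h,\ \mp\frac1{2q}\int x_2h\Big).$$
Solve (\ref{EL}) for $h''$, and the two orthogonality conditions for $h'(\pm q)$. The problem takes the form $\mathcal Lh=\mathcal N(h)$, where
$$\mathcal Lh=\Big(h''-4h+\frac1q\int h+\frac{4x_2}q\int x_2h,\ \ h'(-q),\ \ h'(q)\Big).$$
By Lemma \ref{ell},
$$\|\mathcal N(h)\|_{C^0\times\Rb^2}\le C\big(\epsilon+\|h\|_{C^2}^2+|\gamma-\tfrac12|\,\|h\|_{C^2}\big).$$

The operator $\mathcal L:C^2\to C^0\times\Rb^2$ is an isomorphism. Indeed, it is associated with the form $\frac14\int|h'|^2+\mathcal Q(h)$, which is coercive by (\ref{Qlow}) because $q^4<1/2$. The map $\mathcal N$ is continuous on a small ball of $C^2$. Its values are equicontinuous, uniformly in $\gamma$. This is because they involve only $h$, $h'$, derivatives of $\Phi$ up to order two, and functions which are uniformly H\"older continuous by Lemma \ref{ell}. Schauder's theorem, applied to $\mathcal L^{-1}\mathcal N$ on a ball of radius $C\epsilon$, gives the first two assertions. The last one follows by reflection symmetry.\hfill$\Box$

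\subsection{Minimality property}

\begin{proposition}\label{min}
There is $\delta_1>0$ with the following property. Suppose that $\Gamma_h$ is critical and that $\epsilon+|\gamma-\frac12|+\|h\|_{C^2}\le\delta_1$. Then every minimizer $w$ of $\I_\gamma$ in $GSBD^2(P)$ satisfies $J_w=\emptyset$ or $J_w=\Gamma_h$.
\end{proposition}

\noindent{\it Proof. }Suppose not, and consider a sequence of counterexamples with $\delta_1\to0$. We omit the index, and $o(\cdot)$ refers to this sequence. Replacing $\Phi$ by $\Phi\circ\Psi_h$, we may assume that $h=0$, and still $\Phi\to\id$ in $C^2$.

If $\Hh(J_w)\to0$, then Lemma \ref{ell} and (\ref{short1}) with $r=0$ give
$$0\ge\I_\gamma(w)-\I_\gamma(w_P)\ge\gamma\Hh(J_w)-C\Hh(J_w)^2 .$$
So $J_w=\emptyset$ eventually, a contradiction. We may thus assume the second alternative of Lemma \ref{comp}.

{\bf Step 1: Approximation of the crack. }By \cite{CFI}, a minimizer of the planar Griffith energy with a quadratic fidelity term and a bounded datum has an essentially closed jump set, and is $C^1$ off its closure. Set
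$$K=\Phi^{-1}(P\cap\overline{J_w}),\qquad v=D\Phi^T\,w\circ\Phi .$$
Then $v\in C^1(R\setminus K)$ and
\begin{equation}\label{pull}
e(v)=D\Phi^T\,(e(w)\circ\Phi)\,D\Phi+\sum_k(w_k\circ\Phi)\,D^2\Phi_k .
\end{equation}
We apply Lemma \ref{lip} to $(v,K)$. By (\ref{pull}) and Lemma \ref{comp}, $Y\to0$. Since $\Hh(K)-2q\to0$, (\ref{lip1}) gives $X\to0$. Since $v_1-\frac12\sgn x_1\to0$ in measure, $g\to0$ in measure, and hence uniformly. Set
$$S=X+Y+\int g^2 .$$
Then $S\to0$ and
\begin{equation}\label{Sb}
\|g\|_{H^1}^2+\|g\|_\infty^2+\Hh(J_w\triangle\Gamma_g)\le CS .
\end{equation}
The domains $P_g^\pm$ have uniform Lipschitz character. Let $w_g$ be the function equal to $w_{P_g^\pm}$ on $P_g^\pm$, and define $w_0$ in the same way. We will compare $w_0$ with $w_g$, and then $w_g$ with $w$. The first order terms will be multiples of
$$\mathcal A:=\int_{-q}^q\big((\kappa\circ\Phi)\det D\Phi\big)(0,y)\,g(y)\,dy ,$$
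where $\kappa$ is the curvature of $\Gamma_0$.

{\bf Step 2: The length. }Let $\xi(y)=\Phi(0,y)$ and $V(y)=\Phi(g(y),y)-\xi(y)$. Then $\xi'=(0,1)+o(1)$ and $V'=(g',0)+o(1)(|g|+|g'|)$. Since $|g'|\le L$, Taylor's formula gives
$$|\xi'+V'|-|\xi'|-T\cdot V'=\sqrt{1+|g'|^2}-1+o(1)(g^2+|g'|^2).$$
We integrate $T\cdot V'$ by parts. The boundary terms are $o(\|g\|_\infty^2)$, because $\Gamma_0$ is orthogonal to $\partial P$. The interior term is $-\mathcal A+o(S)$. Therefore
$$\Hh(\Gamma_g)-\Hh(\Gamma_0)=\Hh(G_g)-2q-\mathcal A+o(S).$$
By (\ref{Sb}), we also have $\Hh(J_w)-\Hh(\Gamma_g)=\Hh(K)-\Hh(G_g)+o(S)$. Adding these identities and using (\ref{lip1}), we obtain
\begin{equation}\label{len}
\Hh(J_w)-\Hh(\Gamma_0)\ge X-CY-\mathcal A-o(S).
\end{equation}

{\bf Step 3: Moving the arc. }We claim that
\begin{equation}\label{shape}
B(w_g)-B(w_0)=\gamma\mathcal A+\mathcal Q(g)+o(S).
\end{equation}
We treat the two terms in (\ref{uncr}) separately. Let $c^\pm$ and $p$ refer to $\Gamma_0$. Then
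$$\sum_\pm\big(M(P_g^\pm)-M(P_0^\pm)\big)=\int_{-q}^q\!\int_0^{g(x_2)}(p\circ\Phi)\det D\Phi\,dx_1dx_2-\sum_\pm\frac1{|P_g^\pm|}\Big|\int_{P_g^\pm}(x-c^\pm)\,dx\Big|^2 .$$
We have $(p\circ\Phi)\det D\Phi=2x_1+o(1)$ in $C^1$, and
$$\int_{P_g^\pm}(x-c^\pm)\,dx=\Big(\frac12\int g,\ \mp\int x_2g\Big)+o(\|g\|_\infty).$$
So the moments contribute
$$\int_{-q}^q\big((p\circ\Phi)\det D\Phi\big)(0,y)\,g(y)\,dy+\mathcal Q(g)+o(S).$$

Now let $U=P_0^\pm$ and $\Theta=\Phi\circ\Psi_g\circ\Phi^{-1}=\id+\mathcal V$. The map $\Theta$ is uniformly bi-Lipschitz from $U$ onto $P_g^\pm$, and $\|\mathcal V\|_{H^1}^2\le CS$. The functional $\zeta\mapsto F_{\Theta(U)}(\zeta\circ\Theta^{-1})$ is quadratic and uniformly coercive on $H^1(U)$. Its coefficients are smooth functions of $\mathcal V$ and $D\mathcal V$, and of integrals of such functions.

By Lemma \ref{ell}, $\zeta_U$ is bounded in $W^{1,\infty}$. Hence the differential of this functional at $\zeta_U$ has norm at most $C\|\mathcal V\|_{H^1}$. It follows that
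\begin{equation}\label{rem}
\zeta_{P_g^\pm}=\zeta_U\circ\Theta^{-1}+r,\qquad\|r\|_{H^1}^2\le CS,
\end{equation}
and that the minimum differs from the value at $\zeta_U$ by $O(S)$. That value equals $F_U(\zeta_U)$, plus a term linear in $\mathcal V$, plus $O(S)$.

The linear term is given by Hadamard's formula $\int_{\partial U}W_U\,\mathcal V\cdot n\,d\Hh$. Indeed, $D\zeta_U\mathcal V\in H^1(U)$ is a test function for the equation of $\zeta_U$, and the variations of $c_U$ and $\Pi_U$ do not contribute since $\Pi_U\zeta_U=0$. On $\partial P$ we have $\mathcal V\cdot n=O(\|g\|_\infty^2)$, because $\Theta$ preserves each side. Thus the second term in (\ref{uncr}) contributes
$$\Lambda^{-1}\int_{-q}^q\big(((W_{P_0^-}-W_{P_0^+})\circ\Phi)\det D\Phi\big)(0,y)\,g(y)\,dy+O(S/\Lambda).$$
Together with (\ref{EL}), this proves (\ref{shape}).

{\bf Step 4: The rest of the crack. }Let $z=w-w_g$ and $D=\int_P(\Lambda Q(e(z))+|z|^2)dx$. We apply Lemma \ref{short} in $P_g^\pm$, using (\ref{Sb}) and (\ref{rem}). Estimate (\ref{short1}) gives
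\begin{equation}\label{bulk}
B(w)-B(w_g)\ge\tfrac12D-o(S).
\end{equation}
By (\ref{uncr}), (\ref{pull}) and (\ref{rem}), we have pointwise
$$|e(v)|\le o(1)+\big(2|e(z)|+o(1)|z|+C\Lambda^{-1}(|r|+|Dr|)\big)\circ\Phi .$$
Similarly, on $\{|x_1|>\frac12\}$,
$$|v_1-\tfrac12\sgn x_1|\le o(1)+2(|z|+\Lambda^{-1}|r|)\circ\Phi .$$
The additive terms $o(1)$ are uniform, so they are eventually below $\eta/2$. Using (\ref{short2}) for the second part of $Y$, we conclude that
\begin{equation}\label{Yb}
Y\le o(1)(D+S)+CD^2 .
\end{equation}

{\bf Step 5: Conclusion. }By (\ref{lip2}), $(\int|g'|)^2\le4qX+o(S)$. Hence (\ref{Qlow}) gives $\mathcal Q(g)\ge\frac12\int g^2-q^4X-o(S)$. Since $w$ is a minimizer, (\ref{len}), (\ref{shape}) and (\ref{bulk}) yield
$$0\ge\tfrac12D+\big(\tfrac12-q^4\big)X+\tfrac12\int g^2-CY-o(S).$$
In particular $D\to0$. Then (\ref{Yb}) shows that $Y=o(D+X+\int g^2)$. As $q^4<1/2$, it follows that eventually $D=X=Y=0$ and $g=0$. By (\ref{Sb}), $J_w=\Gamma_0$, which is a contradiction.\hfill$\Box$

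\subsection{The critical load}

\begin{coro}\label{load}
If $\epsilon$ is small enough, there exist $\gamma_P=\frac12+O(\epsilon)$ and an arc $\Gamma_P=\Gamma_h$, critical for $\gamma_P$ and with $\|h\|_{C^2}\le C\epsilon$, such that:
\begin{itemize}
\item for $\gamma>\gamma_P$, the only minimizer of $\I_\gamma$ is the uncracked state $w_P$;
\item for $\gamma=\gamma_P$, there are exactly two minimizers, with jump sets $\emptyset$ and $\Gamma_P$;
\item for $\gamma<\gamma_P$, $w_P$ is not a minimizer.
\end{itemize}
If $P$ is a rectangle, then $\Gamma_P$ is its midline.
\end{coro}

\noindent{\it Proof. }Minimizers exist by compactness. For $\gamma$ in a fixed small neighborhood of $1/2$, let $\Gamma_{h_\gamma}$ be given by Lemma \ref{crit}. By (\ref{uncr}), cutting along this arc changes the energy by $2q\gamma-q+O(\epsilon)$. By Proposition \ref{min}, it is the only alternative to $w_P$.

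The set of those $\gamma$ for which $w_P$ is minimal is therefore a closed half-line $[\gamma_P,\infty)$, with $\gamma_P=\frac12+O(\epsilon)$. For $\gamma>\gamma_P$, every nonempty crack is strictly worse than no crack. For $\gamma$ slightly below $\gamma_P$, the arc $\Gamma_{h_\gamma}$ is minimal. As $\gamma\uparrow\gamma_P$, a subsequence of $h_\gamma$ converges in $C^2$. By Lemma \ref{ell}, the limit arc is minimal for $\gamma_P$. By Proposition \ref{min}, it equals $\Gamma_{h_{\gamma_P}}$ and is the only nonempty minimal crack.\hfill$\Box$\\

In the original variables, this defines the load $t_P:=(8/(\gamma_Pa_P^3))^{1/2}$. The two parts of $P\setminus\Gamma_P$ are again quadrangles. We call them the children of $P$.

\section{The quasistatic evolution}\label{evolution}

\subsection{Convergence of the shapes}

\noindent For a child $P'$, Corollary \ref{load} only gives $\delta_{P'}\le C\epsilon$, and this cannot be iterated indefinitely. We now construct a quantity which contracts. In this subsection $q\in[2/3,3/4]$.

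On $\partial P$ and on $\Gamma_P$, let $\vartheta$ be the small oriented angle from the nearest coordinate direction to the tangent. All junctions are right angles, so $\vartheta$ is continuous. Parametrize each side over $[-1,1]$ with constant speed. For a function $\varphi$ on $[-1,1]$, let $\widetilde\varphi$ be $\varphi$ minus its affine interpolant at $\pm1$.

A {\it marking} of $P$ consists of two choices. The first is a numbering of the sides, in which $1,2$ are long and $3,4$ are short. The second is a splitting $\vartheta_i=\varphi_i+\psi_i$ of $\vartheta$ on each side, with $\varphi_i\in C^2$ and $\psi_i\in C^1$. Set
$$d_i=|\vartheta_i(1)-\vartheta_i(-1)|,\quad k_i=\tfrac12\|\varphi_i''\|_\infty,\quad r_i=\|\psi_i'\|_\infty,\quad m=|\widetilde\vartheta_1(0)| .$$
Given $\tau\in(0,1)$, let $N$ be the least number such that, componentwise,
\begin{equation}\label{weights}
\begin{gathered}
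d\le(100,64,62,53)N,\qquad k\le(72,20,19,6)N,\\
m\le11N,\qquad r\le(3,3,2,2)\tau N .
\end{gathered}
\end{equation}
Then $\delta_P\le CN$. Conversely, the choice $\varphi_i=0$ gives $N\le C\delta_P/\tau$.

\begin{lemma}\label{contr}
For a suitable $\tau$ the following holds. If $N+\Lambda^{-1}$ is small enough, then each child of $P$ has a marking with
$$N'\le0.99\,N+C(N^2+\Lambda^{-1}).$$
\end{lemma}

\noindent{\it Proof. }{\bf Step 1: The new side. }Let $\vartheta_0$ be the angle on $\Gamma_P$, also parametrized over $[-1,1]$. Let $\beta$ be the angle from the $x_1$-axis to $c^+-c^-$. Along $\Gamma_P$,
$$\kappa=-\frac{d\vartheta}{d\sigma},\qquad\frac{dp}{d\sigma}=2|c^+-c^-|\sin(\beta-\vartheta).$$
Up to $O(\epsilon)$, we have $\gamma_P=1/2$, $|c^+-c^-|=1$ and $\Hh(\Gamma_P)=2q$. So (\ref{EL}) says that $\vartheta_0'=f+O(\Lambda^{-1})$, where $f'=4q^2(\vartheta_0-\beta)+O(\epsilon^2)$.

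Let $\varphi_0$ solve $\varphi_0''=4q^2(\varphi_0-\beta)$, with the same end values as $\vartheta_0$. The difference $\psi_0=\vartheta_0-\varphi_0$ then satisfies
\begin{equation}\label{psi}
\|\psi_0\|_{C^1}\le C(N^2+\Lambda^{-1}).
\end{equation}
Write $\vartheta_0(\pm1)=\bar\vartheta\pm d_0/2$ and $b=\beta-\bar\vartheta$. Then
\begin{equation}\label{phi}
\varphi_0(s)=\bar\vartheta+b\Big(1-\frac{\cosh2qs}{\cosh2q}\Big)+\frac{d_0}2\,\frac{\sinh2qs}{\sinh2q}.
\end{equation}

{\bf Step 2: The estimate of $b$. }We write $\simeq$ and $\lesssim$ for equalities and inequalities valid up to an error $C(\tau N+N^2+\Lambda^{-1})$, with $C$ independent of $\tau$.

Represent the long sides as $x_2=\pm q+f_\pm(x_1)$, the short sides as $x_1=\pm1+g_\pm(x_2)$, and $\Gamma_P$ as $x_1=g_0(x_2)$. To first order,
$$2q\,c_2^-\simeq q\int_{-1}^0(f_++f_-)+\int x_2(g_0-g_-),\qquad 2q\,c_2^+\simeq q\int_0^1(f_++f_-)+\int x_2(g_+-g_0).$$
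Moreover, $\beta\simeq c_2^+-c_2^-$. The slope of each $f$ is $\simeq\vartheta$, and that of each $g$ is $\simeq-\vartheta$. Introduce the two averages
$$\langle\varphi\rangle=\int_{-1}^1(1-|s|)\varphi\,ds,\qquad[\varphi]=\frac34\int_{-1}^1(1-s^2)\varphi\,ds,$$
and set $\chi=2q^2/3\in[\frac8{27},\frac38]$. Integration by parts gives
$$\beta\simeq\tfrac12\langle\vartheta_1+\vartheta_2\rangle+\chi\big([\vartheta_0]-\tfrac12[\vartheta_3+\vartheta_4]\big).$$

The ends of $\Gamma_P$ have parameters $O(\epsilon)$ on the long sides, so $\bar\vartheta\simeq\frac12(\vartheta_1+\vartheta_2)(0)$. By (\ref{psi}) and (\ref{phi}), $[\vartheta_0]\simeq\bar\vartheta+\lambda b$, where $\lambda=1-[\cosh2qs]/\cosh2q$. This number is nonnegative and increases with $q$. Since $[\cosh\frac32s]\ge1.225$ and $\cosh\frac32<2.36$, we have $\lambda\le1/2$. The affine interpolants cancel, because $\vartheta$ is continuous at the corners. We are left with
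\begin{equation}\label{beq}
(1-\chi\lambda)\,b\simeq\frac12\sum_{i=1,2}\big(\langle\widetilde\varphi_i\rangle-(1-\chi)\widetilde\varphi_i(0)\big)-\frac\chi2\sum_{i=3,4}[\widetilde\varphi_i].
\end{equation}
Since $|\widetilde\varphi_i|\le k_i(1-s^2)$, we have $|[\widetilde\varphi_i]|\le\frac45k_i$. Also,
$$\langle\widetilde\varphi_i\rangle-(1-\chi)\widetilde\varphi_i(0)=-\int_{-1}^1\Big(\frac\chi2(1-|s|)-\frac16(1-|s|)^3\Big)\varphi_i''\,ds .$$
The modulus of this integral is at most $(\frac16+|\chi-\frac13|)k_i\le\frac5{24}k_i$. As $1-\chi\lambda\ge\frac{13}{16}$, (\ref{beq}) and (\ref{weights}) give
$$|b|\lesssim0.13\,(k_1+k_2)+0.19\,(k_3+k_4)\le17N .$$

{\bf Step 3: The marking of a child. }Its side $1$ is $\Gamma_P$, with the splitting $\varphi_0+\psi_0$. Its side $2$ is the short side inherited from $P$. Its sides $3$ and $4$ are the parts of the sides $1$ and $2$ of $P$, respectively. These three sides keep their splittings. On the last two, the parameter is rescaled by a factor $\frac12+O(\epsilon)$.

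Comparing the values of $\vartheta$ at the corners and at the ends of $\Gamma_P$, we find
\begin{align*}
d_1'&\lesssim\tfrac12(d_3+d_4)+m+k_2\le88.5N,& d_2'&\le\max(d_3,d_4)\le62N,\\
d_3'&\lesssim\tfrac12d_1+m\le61N,& d_4'&\lesssim\tfrac12d_2+k_2\le52N .
\end{align*}
Using (\ref{phi}), $|d_0|=d_1'$ and $2q\le3/2$, we get
$$k_1'\le\tfrac98\big(\tfrac12d_1'+|b|\big)\lesssim69N,\qquad m'\lesssim0.58\,|b|\lesssim10N .$$
For the inherited sides,
$$k_2'\le\max(k_3,k_4)\le19N,\qquad k_3'\lesssim k_1/4\le18N,\qquad k_4'\lesssim k_2/4\le5N .$$
Finally, by (\ref{psi}), $r'\le(0,2,\frac32,\frac32)\tau N+C(N^2+\Lambda^{-1})$.

Each of these bounds is at most $61/62$ times the corresponding bound in (\ref{weights}). The lemma follows by choosing $\tau$ small.\hfill$\Box$

\subsection{Proof of the main theorem}

\noindent{\it Proof of Theorem \ref{main}. }{\bf Step 1: The tree. }Starting from $\omega$, we apply Corollary \ref{load} repeatedly. Each of the first $j$ divisions approximately halves the aspect ratio. After them, every fragment has $a_P/b_P$ close to $2^{-j}\rho$, and its $\delta_P+\Lambda^{-1}$ tends to zero with $\delta_0$.

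Follow any branch from there, and index the quantities by the generation. As long as $\rho_n=a_n/b_n\in[\frac43,\frac32]$ and $\epsilon_n$ is small, we have
$$a_{n+1}=b_n(1+O(\epsilon_n)),\qquad b_{n+1}=\tfrac12a_n(1+O(\epsilon_n)),\qquad\Lambda_{n+1}\ge\tfrac32\Lambda_n .$$
By Lemma \ref{contr}, for a large constant $A$, the quantity $N_n+A\Lambda_n^{-1}$ is multiplied at each step by at most $\theta=0.995$. Hence $\epsilon_n\le C\theta^n$, and $\sum_n\epsilon_n$ tends to zero with $\delta_0$.

At each step, $|\log(\rho_n/\sqrt2)|$ changes by $O(\epsilon_n)$. The interval $(\frac43,\frac32)$ is symmetric about $\sqrt2$ on the logarithmic scale. So $\rho_n$ never leaves it if $\delta_0$ is small, and the construction continues indefinitely.

The recursion for $a_n$ and $b_n$, together with $t_P^2a_P^3=8/\gamma_P$, gives the estimates on $P$ in (c). It also gives $t_{P'}>t_P$, and hence (a). Assertion (d) follows from Corollary \ref{load}. The arcs of generation $n$ have total length comparable to $2^{n/2}a_\omega$, and their loads are comparable to $(2^{n/2}/a_\omega)^{3/2}$. The bound on $\Hh(K(t))$ will therefore follow from (b). Note that only finitely many $t_P$ lie below any given load.

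{\bf Step 2: Existence. }Let $K(t)$ be as in (b). The energy splits as a sum over the components $P$ of $\omega\setminus K(t)$, and each of them has $t\le t_P$. So (ii) follows from Corollary \ref{load}. The crack is constant between consecutive critical loads. At $t=t_P$, cutting along $\Gamma_P$ does not change the energy. This gives (iii), and (i) is clear.

{\bf Step 3: Uniqueness. }Let $K(t)$ be any quasistatic evolution, and set $K(s+)=\bigcap_{i\ge1}K(s+1/i)$. Since $\mathcal B(K(\cdot))$ is nonincreasing, (iii) gives $\E(t,K(t))\le\E(t,K(s))$ for $s\le t$. Applying this at $s+1/i$ and using $\mathcal B(K(s+1/i))\le\mathcal B(K(s+))$, we also get
\begin{equation}\label{frozen}
\E(t,K(t))\le\E(t,K(s+))\qquad\text{for }s<t .
\end{equation}
Let $s_0=0$, and let $s_1<s_2<\dots$ be the distinct values of $t_P$. Set $K_n=\bigcup_{t_P\le s_n}\Gamma_P$. By (iii), $K(0+)=\emptyset=K_0$. Assume that $K(s_n+)=K_n$.

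Let $s_n<t\le s_{n+1}$. In each component $P$ of $\omega\setminus K_n$, the empty crack is a global minimizer. By (\ref{frozen}), $K(t)\cap P$ must be a global minimizer too. By Corollary \ref{load}, it is empty, or else $t=t_P$ and it equals $\Gamma_P$. So $K(t)$ has the form stated in (b).

Now let $K^+=K(s_{n+1}+)$. Apply compactness to the minimizers defining $\mathcal B(K(t))$, as $t\downarrow s_{n+1}$. The limit has its jump set in $K^+$. This follows from lower semicontinuity on the complements of compact subsets of $K^+$, since $\Hh(K(t)\setminus K^+)\to0$. As the energy is continuous by (iii),
$$\E(s_{n+1},K^+)\le\E(s_{n+1},K(s_{n+1})).$$
The previous argument shows that $K^+$ is the union of $K_n$ and of some arcs $\Gamma_P$ with $t_P=s_{n+1}$.

We apply (\ref{short1}), with $r=0$, in each of the finitely many components of $\omega\setminus K^+$. For $t$ slightly larger than $s_{n+1}$, this gives
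$$\E(t,K(t))\ge\E(t,K^+)+\tfrac12\Hh(K(t)\setminus K^+).$$
By (\ref{frozen}), $K(t)=K^+$ for such $t$. By (ii) and Corollary \ref{load}, no fragment with $t_P=s_{n+1}<t$ can be intact. Thus $K^+=K_{n+1}$, which completes the induction.\hfill$\Box$

\begin{rmk}\label{local}{\rm
Consider a quasistatic evolution of an arbitrary film $\omega$. Suppose that at some load $t_0$ it contains a detached, uncracked quadrangle $P$ which satisfies (\ref{hyp}). Then $P$ follows the cascade of Theorem \ref{main} from then on.

Indeed, for $t\ge t_0$ the energy and the minimality condition split between $P$ and the rest of the film. On each part, minimality at $s<t$ tested with $K(t)$ gives
$$\E(t,K(t))-\E(s,K(s))\ge(t^2-s^2)\,\mathcal B(K(t)).$$
Passing to Riemann sums yields one inequality of the energy balance on each part. Their sum is an equality, so both are equalities. Step 3 then applies in $P$, starting from $t_0$.}
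\end{rmk}

\end{document}
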